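# A DIRECT PROOF OF DWORK'S CONJECTURE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The purpose of this paper is to give a short proof of the following theorem of Wan [16][17], which settled a conjecture of Dwork [5]. The definitions are recalled in section 2.

**Theorem 1.1** (Wan). *For every overconvergent $\sigma$-module $(M,\phi)$ of finite rank on a smooth affine variety $X/\mathbf F_q$ and every $s\in\mathbf Q$, the slope $s$ L-function $L_s(\phi,T)$ is meromorphic on all of $\mathbf C_p$.*

The Frobenius lifting $\sigma$ is arbitrary, $\phi$ need be neither injective nor ordinary, and the slope $s$ part may have any rank. We prove a little more, namely that

$$L_s(\phi,T)=\prod_{j=1}^{J}\det(I-T\Theta_j)^{\pm1}\tag{1.1}$$

for finitely many completely continuous operators $\Theta_j$. We call a series of this shape a **finite Fredholm product**.

The obstacle is that the pure slope pieces of $\phi$ are seldom overconvergent, and without a growth condition an L-function need not be meromorphic [14]. Wan overcomes it in two stages. In [16] he reduces the problem to rank one, by means of Grothendieck's specialization theorem, the Hodge-Newton decomposition, Katz's isogeny theorem [8] and an induction on the radius of meromorphy. In [17], building on [15], he treats rank one with limits of symmetric powers and an infinite rank form of Monsky's trace formula [10]. The resulting formula for $L_s(\phi,T)$ is an infinite product. Grosse-Klönne [6], using ideas of Coleman, extended the method to families. Haessig [7] simplified the ordinary rank one case over a torus with the standard Frobenius lifting, so that Dwork's trace formula suffices there.

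Our proof treats all cases together and uses none of these results. Apart from the definitions, it quotes only Dwork's splitting function [3][4] and Serre's theory of Fredholm determinants [13].

The idea is to enlarge the ring of overconvergent functions. To the usual Teichmüller coordinates $t$ we adjoin finitely many functions $z$ on which Frobenius acts by a contraction:

$$\sigma t=t^q,\qquad \sigma z=\varpi\, g(t,z).\tag{1.2}$$

Here $|\varpi|<1$, and $g$ is overconvergent with integral coefficients. An overconvergent series in such $t$ and $z$ is called an **admissible function**. In section 3 we show that the matrix of $\phi$ is admissible, because any Frobenius lifting differs from the standard one by coordinates of type $z$.

Section 4 shows that the new coordinates do no harm to the L-function. In the trace formula they contribute only a Jacobian denominator, which is cleared by exterior powers.

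**Theorem 1.2.** *Let $W$ be a square matrix of admissible functions on an affine variety $Y/\mathbf F_q$. Then $L(W/Y,T)$ is a finite Fredholm product.*

Section 5 shows that admissibility, unlike overconvergence, survives the slope decomposition. The reason is that the equation for a Frobenius stable subspace is again of the form (1.2).

**Theorem 1.3.** *Let $B$ be a square matrix of admissible functions on an irreducible affine variety $Y/\mathbf F_q$. There are a non-empty affine open set $U\subset Y$, finitely many rational numbers $\lambda_i$, and admissible matrices $W_i$ on $U$ with admissible inverses, such that $B$ and $\bigoplus_i\pi^{\lambda_i}W_i$ have the same Euler factor at every closed point of $U$.*

Theorem 1.1 follows from these two results by Noetherian induction. Section 6 adds the case of powers of $\phi$ and a polynomial bound for the number of zeros and poles.

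Several ingredients are borrowed, although we prove them in the form needed.

- Lemma 4.1 is Dwork's trace formula [3] for an infinite matrix, as in [15] and [7]. Additive characters are used in it as in [16, section 9].
- Lemma 4.2 and the exterior power device are the method of Atiyah-Bott [1] and Ruelle [11]. The system (1.2) is a $p$-adic analogue of the analytic hyperbolic maps studied by Rugh [12]. The matrix $G$ that we attach to it plays the role of Wan's limiting $\sigma$-module.
- The construction of a stable subspace by a fixed point argument goes back to Dwork [5], and the rescaled cyclic basis in Lemma 5.2 is classical in Dieudonné theory.
- We construct the stable subspace of *larger* slopes, after inverting $\sigma$. This is the idea of de Jong's reverse filtration [2], see also [9, Proposition 5.11].

What we add is the class of admissible functions, for which the trace formula and the slope decomposition hold at the same time.

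## 2. $\sigma$-modules and their L-functions

In this section, we recall the definitions and restate them in terms of matrix valued functions. Varieties are reduced, but may be singular or reducible.

Let $R$ be the ring of integers of a finite extension of $\mathbf Q_p$, with uniformizer $\pi$ and residue field $\mathbf F_q$. We regard $R$ as a subring of the ring of integers $\mathcal O$ of $\mathbf C_p$, whose residue field is $\bar{\mathbf F}_q$. We normalize $\operatorname{ord}\pi=1$ and fix compatible powers $\pi^\lambda$ for $\lambda\in\mathbf Q$. The Teichmüller representative of $a\in\bar{\mathbf F}_q$ is written $[a]$.

A power series $\sum c_a\xi^a$ in finitely many variables is **overconvergent** if $\operatorname{ord}c_a\ge\epsilon|a|-c$ for some $\epsilon>0$ and some $c$. Those with coefficients in $R$ form a ring $R[\xi]^\dagger$. Its elements are the sums $\sum_k\pi^kP_k$ of polynomials over $R$ with $\deg P_k=O(k+1)$. This description shows that overconvergent series over $R$ are stable under partial derivatives and under substitution into one another.

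The data of Theorem 1.1 are as follows. We are given a flat $R$-algebra $A=R[\xi_1,\dots,\xi_n]^\dagger/\mathfrak a$ with $X=\operatorname{Spec}A/\pi A$, and an $R$-algebra endomorphism $\sigma$ of $A$ lifting the $q$-th power map. An overconvergent $\sigma$-module is a finite free $A$-module $M$ with a $\sigma$-linear endomorphism $\phi$. In a basis, $\phi$ acts on columns by $v\mapsto B\,\sigma v$, where $B$ is a square matrix over $A$.

Let $y\in X(\bar{\mathbf F}_q)$ have degree $d$. Let $R_d\subset\mathcal O$ be the unramified extension of $R$ of degree $d$, with Frobenius automorphism $\tau$. The Teichmüller lifting of $y$ with respect to $\sigma$ is the $R$-algebra map $\hat y:A\to R_d$ which lifts $y$ and satisfies

$$\hat y\circ\sigma=\tau\circ\hat y=\widehat{y^q},$$

see [10]. We write $a(y)=\hat y(a)$ for $a\in A$. Then $(\sigma a)(y)=a(y^q)$, and the $d$-th iterate of the fibre of $\phi$ at $y$ has matrix $B(y)B(y^q)\cdots B(y^{q^{d-1}})$.

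Thus only the function $y\mapsto B(y)$ matters. For any variety $Y/\mathbf F_q$ and any function $w$ on $Y(\bar{\mathbf F}_q)$, we put $(\sigma w)(y)=w(y^q)$. On functions, $\sigma$ is bijective.

**Definition 2.1.** Let $B$ be a function from $Y(\bar{\mathbf F}_q)$ to the $r\times r$ matrices over $\mathbf C_p$. Put $B_m=B\cdot\sigma B\cdots\sigma^{m-1}B$ and

$$L(B/Y,T)=\prod_{y}\det\bigl(I-T^{d}B_d(y)\bigr)^{-1},$$

where $y$ runs over representatives of the closed points and $d=\deg y$. The series $L_s(B/Y,T)$ is obtained by keeping in each Euler factor only the eigenvalues $\alpha$ of $B_d(y)$ with $\operatorname{ord}\alpha=sd$. For the matrix $B$ of $\phi$, this series is $L_s(\phi,T)$.

Replacing $y$ by $y^q$ permutes the factors of $B_d(y)$ cyclically. Hence the Euler factors are well defined, and they do not change when $B$ is replaced by $\sigma B$. Nor do they change when $B$ is replaced by $E^{-1}B\,\sigma E$, where $E$ is a function with invertible values. Taking logarithms gives

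$$L(B/Y,T)=\exp\Bigl(\sum_{m\ge1}\frac{T^m}{m}\sum_{y\in Y(\mathbf F_{q^m})}\operatorname{Tr}B_m(y)\Bigr).\tag{2.1}$$

## 3. Admissible functions

In this section and the next, we fix an integer $e\ge2$ and put $\varpi=\pi^{1/e}$. The ring $R'=R[\varpi]$ still has residue field $\mathbf F_q$, and $\varpi^2$ divides both $\pi$ and $q$. Let $Y$ be an affine variety over $\mathbf F_q$. For a regular function $f$ on $Y$, let $[f]$ be the function $y\mapsto[f(y)]$. It satisfies $\sigma[f]=[f]^q$.

**Definition 3.1.** A **chart** on $Y$ consists of a tuple $t=([f_1],\dots,[f_n])$, with the $f_i$ regular on $Y$, and a tuple $z=(z_1,\dots,z_N)$ of functions $Y(\bar{\mathbf F}_q)\to\mathcal O$, such that

$$\sigma z=\varpi\,g(t,z)\tag{3.1}$$

for some $N$-tuple $g$ of series in $R'[\xi,\zeta]^\dagger$. Here $\xi$ and $\zeta$ are tuples of $n$ and $N$ variables. A function is **admissible** if it equals $F(t,z)$ for some chart and some $F\in R'[\xi,\zeta]^\dagger$. The set of admissible functions is denoted by $\mathcal A_e(Y)$.

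Two charts can be concatenated, so finitely many admissible functions can always be written in one chart. It follows that $\mathcal A_e(Y)$ is an $R'$-algebra, stable under $\sigma$ and under substitution into overconvergent series over $R'$. In particular, the elements of $1+\varpi\mathcal A_e(Y)$ are units. Admissibility is preserved by restriction to an affine subvariety, and by replacing $e$ with a multiple.

**Lemma 3.2.** *Let $w$ be a tuple of admissible functions and let $g$ be a tuple of overconvergent series over $R'$. Then the equation $\sigma Z=\varpi g(w,Z)$ has a solution $Z$ with admissible entries.*

*Proof.* The tuples of $\mathcal O$-valued functions form a complete metric space for the supremum norm. Since $g$ has integral coefficients, the map $Z\mapsto\sigma^{-1}(\varpi g(w,Z))$ multiplies distances by at most $|\varpi|$. It therefore has a fixed point $Z$. If $w$ is written in the chart $(t,z)$, then $(t,(z,Z))$ is again a chart. $\square$

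**Lemma 3.3.** *Let $x=(x_1,\dots,x_n)$ be a tuple of $\mathcal O$-valued functions with $x_i\equiv[f_i]\pmod{\pi\mathcal O}$ at every point, where the $f_i$ are regular on $Y$. Suppose that*

$$\sigma x_i=x_i^q+\pi F_i(x),\qquad F_i\in R[\xi]^\dagger.$$

*Then $x_i\in[f_i]+\varpi\mathcal A_e(Y)$ for all $i$.*

*Proof.* Put $t_i=[f_i]$ and $z_i=(x_i-t_i)/\varpi$. The $z_i$ take values in $\mathcal O$, and

$$\varpi\,\sigma z_i=(t_i+\varpi z_i)^q-t_i^q+\pi F_i(t+\varpi z).$$

The right side is an overconvergent series in $(t,z)$ whose coefficients are all divisible by $\varpi^2$. Thus $(t,z)$ is a chart. $\square$

**Corollary 3.4.** *The matrix of an overconvergent $\sigma$-module on $X$ is admissible.*

*Proof.* Since $\sigma$ lifts the $q$-th power map, the functions $x_i(y)=\hat y(\xi_i)$ satisfy the hypotheses of Lemma 3.3. Each element of $A$ gives an overconvergent series in these functions. $\square$

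**Corollary 3.5.** *For each $w\in\mathcal A_e(Y)$, there is a regular function $f$ on $Y$ with $\sigma w\in[f]+\varpi\mathcal A_e(Y)$.*

*Proof.* Write $w=F(t,z)$. Then $\sigma w=F(t^q,\varpi g(t,z))$ lies in $P(t)+\varpi\mathcal A_e(Y)$ for some polynomial $P$ over $R$. Let $f=\bar P(f_1,\dots,f_n)$, where $\bar P$ is the reduction of $P$. The values of $P(t)$ lie in unramified extensions of $R$, so $P(t)\equiv[f]\pmod{\pi\mathcal O}$. As $P(\xi^q)\equiv P(\xi)^q\pmod\pi$, Lemma 3.3 applies to the tuple $(t,P(t))$. It gives $P(t)\in[f]+\varpi\mathcal A_e(Y)$. $\square$

## 4. The trace formula

In this section, we prove Theorem 1.2. We begin by stating the two classical facts that we use.

The first is Serre's theory [13]. A completely continuous operator $\Theta$ on a $\mathbf C_p$-Banach space with an orthonormal basis has a trace. The trace is the sum of the diagonal entries and does not depend on the orthonormal basis. The series

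$$\det(I-T\Theta)=\exp\Bigl(-\sum_{m\ge1}\operatorname{Tr}(\Theta^m)\frac{T^m}{m}\Bigr)$$

is entire. A bounded matrix with countable index set, whose columns tend to zero in the supremum norm, defines such an operator on row vectors.

Call $(S_m)_{m\ge1}$ a **trace sequence** if it is a finite $\mathbf Z$-linear combination of sequences $(\operatorname{Tr}\Theta^m)$. Then $\exp(\sum S_mT^m/m)$ is a finite Fredholm product. If $(S_m)$ is a trace sequence, so is $(c^mS_m)$ for $c\in\mathbf C_p$, and hence so is $((q^m-1)^nS_m)$.

The second is Dwork's splitting function [3][4]. If $\gamma^{p-1}=-p$, the series $\theta(\xi)=\exp(\gamma(\xi-\xi^q))$ is overconvergent. There is a non-trivial additive character $\chi$ of $\mathbf F_p$ such that

$$\prod_{i=0}^{m-1}\theta([a]^{q^i})=\chi(\operatorname{Tr}_{\mathbf F_{q^m}/\mathbf F_p}a),\qquad a\in\mathbf F_{q^m}.\tag{4.1}$$

Our first lemma deals with the coordinates $t$.

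**Lemma 4.1.** *Let $G(\xi)=\sum_{a\in\mathbf N^n}G_a\xi^a$, where the $G_a$ are square matrices over $\mathbf C_p$ with a common countable index set. Assume that*

$$\operatorname{ord}(G_a)_{\alpha\beta}\ge\epsilon|a|+\ell(\beta)-c,\tag{4.2}$$

*where $\epsilon>0$, $\ell\ge0$ and $\ell(\beta)\to\infty$. Then for each closed subvariety $Y\subset\mathbf A^n$, the sums*

$$S_m=\sum_{y\in Y(\mathbf F_{q^m})}\operatorname{Tr}\bigl(G([y])\,G([y]^q)\cdots G([y]^{q^{m-1}})\bigr)$$

*form a trace sequence.*

*Proof.* Let $Y$ be defined by $P_1=\dots=P_k=0$. Take new variables $\eta_1,\dots,\eta_k$ and write $\sum_j\eta_jP_j(\xi)=\sum_\mu c_\mu\mu$, where $\mu$ runs over finitely many monomials in $(\xi,\eta)$ and $c_\mu\in\mathbf F_q$. The matrix $G\cdot\prod_\mu\theta([c_\mu]\mu)$ satisfies an estimate (4.2) in $n+k$ variables. By (4.1) and the orthogonality of characters, its $m$-th sum over $\mathbf A^{n+k}$ is $q^{km}S_m$. Affine space is a disjoint union of coordinate tori, and setting variables equal to zero preserves (4.2). It is therefore enough to prove the assertion with $\mathbf G_m^n$ in place of $Y$.

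Expand the product and sum over $y$. The rearrangements are valid because, by (4.2), the terms tend to zero. We obtain

$$S_m=(q^m-1)^n\sum\operatorname{Tr}(G_{a_0}\cdots G_{a_{m-1}}),$$

where the sum is over those $a_i\in\mathbf N^n$ for which $\sum_iq^ia_i=(q^m-1)b_0$ with $b_0\in\mathbf N^n$. Read modulo successive powers of $q$, this relation shows that the recursion $b_{i+1}=(a_i+b_i)/q$ stays in $\mathbf N^n$, and it gives $b_m=b_0$. Conversely, if $b_m=b_0$, then the $a_i=qb_{i+1}-b_i$ satisfy the relation.

We may take $\epsilon$ rational. Put $G_a=0$ for $a\notin\mathbf N^n$, and form the block matrix

$$\Theta=\bigl(\pi^{\epsilon(|b|-|b'|)}G_{qb'-b}\bigr)_{b,b'\in\mathbf N^n}.$$

The powers of $\pi$ cancel around a cycle, so $S_m=(q^m-1)^n\operatorname{Tr}\Theta^m$. By (4.2), each entry in the column $(b',\beta)$ of $\Theta$ has order at least

$$\epsilon(q-1)|b'|+\ell(\beta)-c.\tag{4.3}$$

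Thus $\Theta$ is completely continuous. $\square$

Our second lemma deals with the coordinates $z$. Let $\mathbf C_p\langle\zeta\rangle$ be the algebra of series in $N$ variables whose coefficients tend to zero, and let $\mathcal O\langle\zeta\rangle$ be its unit ball. The space $H=\mathbf C_p\langle\zeta\rangle^r$ has the orthonormal basis $\zeta^v\mathbf e_j$, where $v\in\mathbf N^N$ and $1\le j\le r$.

**Lemma 4.2.** *Let $w$ be an $r\times r$ matrix over $\mathcal O\langle\zeta\rangle$. Let $h$ be an $N$-tuple in $\varpi\mathcal O\langle\zeta\rangle$ with a fixed point $z^*\in\mathcal O^N$, and let $J$ be the Jacobian matrix of $h$ at $z^*$. Then the operator $F\mapsto w\cdot(F\circ h)$ on $H$ is completely continuous, and its trace is*

$$\frac{\operatorname{Tr}w(z^*)}{\det(I-J)}.$$

*Proof.* The image of $\zeta^v\mathbf e_j$ has norm at most $|\varpi|^{|v|}$, which gives complete continuity. Translation by $z^*$ is an isometric automorphism of $H$, so we may assume that $z^*=0$. The image of $\zeta^v\mathbf e_j$ is then $(J\zeta)^vw(0)\mathbf e_j$ plus terms of degree greater than $|v|$. Hence the trace is $\operatorname{Tr}w(0)\sum_{k\ge0}\operatorname{Tr}\operatorname{Sym}^kJ$. Since $J\equiv0\pmod\varpi$, the last sum converges to $\det(I-J)^{-1}$. $\square$

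*Proof of Theorem 1.2.* Write the given $r\times r$ matrix as $W(t,z)$ in a chart (3.1), with $W(\xi,\zeta)$ a matrix over $R'[\xi,\zeta]^\dagger$. After adding coordinates to $t$, we may assume that $(f_1,\dots,f_n)$ embeds $Y$ as a closed subvariety of $\mathbf A^n$. Then $t(y)=[y]$. Let $G(\xi)$ be the matrix of the operator

$$F(\zeta)\longmapsto W(\xi,\zeta)\,F(\varpi g(\xi,\zeta))$$

on $H$, with $\xi$ as a parameter. Its column $(v,j)$ lists the coefficients in $\zeta$ of $(\varpi g)^vW\mathbf e_j$.

The entries of $g$ and $W$ are both integral and overconvergent. So for small enough $\epsilon>0$, their coefficients of $\xi^a\zeta^u$ have order at least $\epsilon|a|-\frac1{2e}$. Multiplying $|v|+1$ such series and the constant $\varpi^{|v|}$, we find that the column $(v,j)$ of $G_a$ has order at least

$$\epsilon|a|+\frac{|v|-1}{2e}.\tag{4.4}$$

Thus Lemma 4.1 applies to $G$.

Let $y\in Y(\mathbf F_{q^m})$. The product $G([y])\cdots G([y]^{q^{m-1}})$ is the matrix of

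$$F\longmapsto W([y],\zeta^{(0)})\cdots W([y]^{q^{m-1}},\zeta^{(m-1)})\,F(\zeta^{(m)}),$$

where $\zeta^{(0)}=\zeta$ and $\zeta^{(i+1)}=\varpi g([y]^{q^i},\zeta^{(i)})$. At $\zeta=z(y)$, equation (3.1) gives $\zeta^{(i)}=z(y^{q^i})$. In particular, $z(y)$ is a fixed point of $\zeta\mapsto\zeta^{(m)}$. Let $D$ be the transpose of $\varpi\,(\partial g/\partial\zeta)(t,z)$. This is an admissible matrix in the same chart. By the chain rule, the Jacobian matrix at the fixed point is the transpose of $D_m(y)$. Lemmas 4.1 and 4.2 now show that

$$S_m(W)=\sum_{y\in Y(\mathbf F_{q^m})}\frac{\operatorname{Tr}W_m(y)}{\det(I-D_m(y))}$$

is a trace sequence.

The same holds for each matrix $W\otimes\wedge^kD$, with the same $D$. Since

$$(W\otimes\wedge^kD)_m=W_m\otimes\wedge^kD_m,\qquad\sum_{k=0}^N(-1)^k\operatorname{Tr}\wedge^kD_m=\det(I-D_m),$$

we conclude that

$$\sum_{y\in Y(\mathbf F_{q^m})}\operatorname{Tr}W_m(y)=\sum_{k=0}^N(-1)^kS_m(W\otimes\wedge^kD)$$

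is a trace sequence. By (2.1), the theorem follows. $\square$

## 5. Slope decomposition

In this section, we prove Theorem 1.3 and then Theorem 1.1. Let $Y$ be an irreducible affine variety over $\mathbf F_q$. A **germ** is a $\mathbf C_p$-valued function on $U(\bar{\mathbf F}_q)$ for a non-empty affine open set $U\subset Y$. Two germs are identified if they agree on a smaller such set.

Let $V_e$ be the ring of germs $w$ such that $\sigma^jw\in\mathcal A_e(U)$ for some $j\ge0$ and some $U$. Then $\sigma$ is an automorphism of $V_e$ which fixes $\varpi=\pi^{1/e}$. If $e$ divides $e'$, then $V_e\subset V_{e'}$.

**Lemma 5.1.** *Every non-zero $w\in V_e$ is a power of $\varpi$ times a unit of $V_e$.*

*Proof.* The assertion is invariant under $\sigma$, so we may assume that $w\in\mathcal A_e(U)$. By Corollary 3.5, $\sigma w=[f]+\varpi w'$ with $w'\in\mathcal A_e(U)$. If $f\ne0$, then $\sigma w=[f](1+\varpi[1/f]w')$ is a unit on the non-empty open set where $f$ is invertible.

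If $f=0$, it suffices to treat $w'$. On the same set $U$, we have

$$0\le\inf_y\operatorname{ord}w'(y)=\inf_y\operatorname{ord}w(y)-1/e<\infty.$$

So this second case can occur only finitely many times in succession. $\square$

Put $V=\bigcup_eV_e$ and $\mathcal K=V[1/\pi]$. By the lemma, $\mathcal K$ is a field, and each non-zero $w\in\mathcal K$ is $\pi^\lambda$ times a unit of $V$. The number $\lambda$ is the order of $w(y)$ for all $y$ in some non-empty open set. We denote it by $\operatorname{ord}w$, and we put $\operatorname{ord}0=\infty$.

**Lemma 5.2.** *Let $\phi$ be a $\sigma$-linear endomorphism of a $\mathcal K$-vector space of finite dimension $r\ge1$, with no proper non-zero stable subspace. Then either $\phi=0$, or $\phi$ has in some basis the matrix $\pi^\lambda W$ with $\lambda\in\mathbf Q$ and $W\in\mathrm{GL}_r(V)$.*

*Proof.* Take $v\ne0$. The first linear relation among $v,\phi v,\phi^2v,\dots$ gives a stable subspace, so $v,\dots,\phi^{r-1}v$ is a basis. Write $\phi^rv=\sum_{i<r}a_i\phi^iv$. If all $a_i$ vanish, then $\phi^{r-1}v$ spans a stable line, so $r=1$ and $\phi=0$. Otherwise, put

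$$\lambda=\min_i\frac{\operatorname{ord}a_i}{r-i},\qquad\psi=\pi^{-\lambda}\phi,\qquad v_i=\psi^iv.$$

Then $\psi v_{r-1}=\sum_{i<r}b_iv_i$, where the $b_i=\pi^{-\lambda(r-i)}a_i$ lie in $V$ and at least one of them is a unit. Let $h$ be the least index for which $b_h$ is a unit. If $h=0$, the matrix of $\psi$ has unit determinant $\pm b_0$, and we are done. We show that $h>0$ is impossible.

Suppose that $0<h<r$. Choose $e$ such that all $b_i$ lie in $V_e$ and $\operatorname{ord}b_i\ge(h+1)/e$ for $i<h$. Put $u_i=\varpi^{h-i}v_i$ for $i<h$, and $u_i=v_i$ for $i\ge h$. Then

$$\psi u_i=\varpi u_{i+1}\quad(i<h),\qquad\psi u_i=u_{i+1}\quad(h\le i<r-1),$$

$$\psi u_{r-1}=\sum_{i<h}\varpi^{i-h}b_iu_i+\sum_{i\ge h}b_iu_i.$$

With diagonal blocks of sizes $h$ and $r-h$, the matrix of $\psi$ in this basis is therefore

$$\begin{pmatrix}\varpi C_{11}&\varpi C_{12}\\ \varpi C_{21}&C_{22}\end{pmatrix}.$$

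All $C_{ij}$ have entries in $V_e$, and $\det C_{22}=\pm b_h$ is a unit of $V_e$.

For an $(r-h)\times h$ matrix $Z$, the columns of $\binom{I}{Z}$ span a stable subspace provided that

$$\varpi C_{21}+C_{22}\,\sigma Z=\varpi Z\,(C_{11}+C_{12}\,\sigma Z).\tag{5.1}$$

For $Z$ with integral values, this is equivalent to

$$\sigma Z=\varpi\,(C_{22}-\varpi ZC_{12})^{-1}(ZC_{11}-C_{21}).\tag{5.2}$$

The inverse here is $\sum_{k\ge0}\varpi^k(C_{22}^{-1}ZC_{12})^kC_{22}^{-1}$. It is an overconvergent series in the entries of $Z$, $C_{12}$ and $C_{22}^{-1}$.

Choose $j$ such that $\sigma^j$ makes the four blocks and $C_{22}^{-1}$ admissible on a common open set. Lemma 3.2 solves (5.2) with these transformed coefficients. Applying $\sigma^{-j}$, we obtain a solution of (5.1) over $V_e$. It gives a stable subspace of dimension $h$, which is a contradiction. $\square$

*Proof of Theorem 1.3.* Choose a maximal chain of subspaces of $\mathcal K^r$ stable under $v\mapsto B\,\sigma v$, and apply Lemma 5.2 to the successive quotients. We get $E\in\mathrm{GL}_r(\mathcal K)$ such that $E^{-1}B\,\sigma E$ is block triangular. Each diagonal block is either zero or of the form $\pi^{\lambda_i}W_i$ with $W_i$ invertible over $V$. Only finitely many germs and identities are involved, so all of this holds pointwise on a non-empty affine open set $U$. There the zero blocks contribute nothing, and $B$ has the Euler factors of $\bigoplus\pi^{\lambda_i}W_i$.

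Finally, replace $W_i$ by $\sigma^jW_i$, which does not change the Euler factors. For large $j$, suitable $e$ and small enough $U$, the matrices $W_i$ and $W_i^{-1}$ become admissible. $\square$

*Proof of Theorem 1.1.* By Corollary 3.4, the matrix $B$ of $\phi$ is admissible on $X$, and hence on every affine subvariety. Every non-empty closed subvariety of $X$ contains an irreducible affine open set, and thus an open set $U$ as in Theorem 1.3. By Noetherian induction, $X$ is a finite disjoint union of such sets $U$.

On each $U$, the corresponding matrices $W_{U,i}$ and their inverses have integral values. So the Euler factors of $\pi^{\lambda_{U,i}}W_{U,i}$ are pure of slope $\lambda_{U,i}$, and

$$L_s(\phi,T)=\prod_U\ \prod_{i:\ \lambda_{U,i}=s}L(W_{U,i}/U,\ \pi^sT).\tag{5.3}$$

By Theorem 1.2, the right side is a finite Fredholm product. This proves (1.1) and the theorem. $\square$

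## 6. The general case

In this section, we treat the form of Dwork's conjecture that involves powers of Frobenius, and we count zeros and poles. For $k\in\mathbf Z$, let $L_s(\phi^k,T)$ be obtained from $L_s(\phi,T)$ by replacing each eigenvalue $\alpha$ in each Euler factor by $\alpha^k$. Its meromorphic continuation is proved in [16, section 8].

**Theorem 6.1.** *For all $s\in\mathbf Q$ and $k\in\mathbf Z$, the series $L_s(\phi^k,T)$ is a finite Fredholm product. There are constants $C$ and $\nu$, depending on $\phi$, $s$ and $k$, such that for all $\rho\ge1$ it has at most $C\rho^\nu$ zeros and poles with $\operatorname{ord}T\ge-\rho$.*

*Proof.* For the first assertion, it suffices to show that $\sum_y\operatorname{Tr}(W_m(y)^k)$ is a trace sequence for each matrix $W$ in (5.3). If $k<0$, we replace $W$ by its inverse transpose and $k$ by $-k$. If $k=0$, we replace $W$ by the identity matrix and $k$ by $1$. So we may assume that $k\ge1$. By Newton's identities, $\operatorname{Tr}(W_m^k)$ is a fixed polynomial over $\mathbf Z$ in the $\operatorname{Tr}\wedge^jW_m$. Each monomial equals $\operatorname{Tr}W'_m$, where $W'$ is a tensor product of exterior powers of $W$. This matrix is admissible, so Theorem 1.2 applies.

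For the second assertion, consider one of the finitely many matrices $\Theta$ that occur. We may assume that it is infinite. Its columns are indexed by $(b',v,j)\in\mathbf N^\nu\times\{1,\dots,r\}$ for some $\nu\ge1$ and some $r$. By (4.3) and (4.4), their orders grow at least linearly in $|b'|+|v|$. The coefficient of $T^i$ in $\det(I-T\Theta)$ is, up to sign, the sum of the principal $i\times i$ minors [13]. Its order is therefore at least $\delta i^{1+1/\nu}-ci$ for some constants $\delta>0$ and $c$. If there are exactly $i>0$ zeros with $\operatorname{ord}T\ge-\rho$, the Newton polygon shows that this coefficient has order at most $i\rho$. Hence $i\le((\rho+c)/\delta)^\nu$. $\square$

We have not considered the variation with $k$. For slope pieces of rank one, it is studied in [17] and [6].

## References

[1] M.F. Atiyah and R. Bott, *A Lefschetz fixed point formula for elliptic complexes* I, Ann. Math., **86**(1967), 374–407.

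[2] A.J. de Jong, *Homomorphisms of Barsotti-Tate groups and crystals in positive characteristic*, Invent. Math., **134**(1998), 301–333.

[3] B. Dwork, *On the rationality of the zeta function of an algebraic variety*, Amer. J. Math., **82**(1960), 631–648.

[4] B. Dwork, *On the zeta function of a hypersurface*, Publ. Math. IHES, **12**(1962), 5–68.

[5] B. Dwork, *Normalized period matrices* II, Ann. Math., **98**(1973), 1–57.

[6] E. Grosse-Klönne, *On families of pure slope L-functions*, Documenta Math., **8**(2003), 1–42.

[7] C.D. Haessig, *Meromorphy of the rank one unit root L-function revisited*, arXiv:1311.1709.

[8] N. Katz, *Slope filtration of F-crystals*, Astérisque, **63**(1979), 113–164.

[9] K.S. Kedlaya, *A p-adic local monodromy theorem*, Ann. Math., **160**(2004), 93–184.

[10] P. Monsky, *Formal cohomology* III, Ann. Math., **93**(1971), 315–343.

[11] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math., **34**(1976), 231–242.

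[12] H.H. Rugh, *The correlation spectrum for hyperbolic analytic maps*, Nonlinearity, **5**(1992), 1237–1263.

[13] J.-P. Serre, *Endomorphismes complètement continus des espaces de Banach p-adiques*, Publ. Math. IHES, **12**(1962), 69–85.

[14] D. Wan, *Meromorphic continuation of L-functions of p-adic representations*, Ann. Math., **143**(1996), 469–498.

[15] D. Wan, *Dwork's conjecture on unit root zeta functions*, Ann. Math., **150**(1999), 867–927.

[16] D. Wan, *Higher rank case of Dwork's conjecture*, J. Amer. Math. Soc., **13**(2000), 807–852.

[17] D. Wan, *Rank one case of Dwork's conjecture*, J. Amer. Math. Soc., **13**(2000), 853–908.
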